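\documentclass[12pt]{article}
\title{Absolutely continuous spectrum of lamplighter random walks and the Anderson--Bernoulli density of states.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\maketitle

\begin{abstract}
The spectral measure of the walk-or-switch lamplighter on $\Z^d$ is the density of states of the Anderson model with a Bernoulli potential. For $d=1$ this measure may be purely singular. We show that for every $d\geq 2$ it is absolutely continuous near both ends of the spectrum. The same holds for the Anderson model with any bounded, nonconstant i.i.d.\ potential, at any strength of the disorder and with no regularity assumption on the single-site law. In particular, the simple random walk on the standard Cayley graph of $C_2\wr\Z^d$, $d\geq 2$, has purely absolutely continuous spectrum near $1$.
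\footnote{{\it 2020 Math. Subj. Class.}: Primary: 47B80; secondary: 20E22, 60B15, 82B44.}
\end{abstract}

\section{Introduction.}

Suppose that every site of $\Z^d$ carries a lamp, and fix $0<\alpha<1$. At each time a lamplighter either switches the lamp where he stands, with probability $\alpha$, or steps to a random neighbour. This is a random walk on the wreath product $C_2\wr\Z^d$. For $\alpha=1/(2d+1)$ it is the simple random walk for the standard generators. Scarabotti and Tolli \cite{ST} analyzed lamplighter walks over finite graphs by splitting the Markov operator along the characters $\chi_\theta$ of the group of lamp configurations. For the present walk, on a discrete torus, their computation gives $\mathcal{M}(\chi_\theta\otimes f)=\chi_\theta\otimes M_\theta f$, where
\begin{equation}\label{reduction}
(M_\theta f)(x)=\frac{1-\alpha}{2d}\sum_{y\sim x}f(y)+\alpha(-1)^{\theta(x)}f(x).
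\end{equation}
For uniformly distributed $\theta$, this is the Anderson model with a Bernoulli potential. On $\Z^d$, the spectral measure of the walk is the density of states of that model, as observed by Grabowski and Vir\'ag (see \cite{GS,KV}). The operators \eqref{reduction} cannot be diagonalized explicitly, and the basic question is the type of this measure.\\

In the switch-walk-switch variant studied in \cite{ST}, the potential is replaced by percolation \cite{LNW}. The spectrum is then pure point when the clusters are finite \cite{GZ,LNW}, while supercritical bond percolation on $\Z^2$ has a continuous part \cite{BSV}. For the Anderson model, Wegner \cite{We} proved that the density of states is absolutely continuous when the single-site law has a bounded density. For a general law one has the log-H\"older continuity of Craig and Simon \cite{CS}; see \cite{Bor} for other graphs. The Bernoulli case is better understood when $d=1$. There the density of states is singular at large disorder \cite{CKM,MM}, and absolutely continuous for certain small algebraic values of the disorder \cite{Bou}. For $d=2$ and $d=3$, localization near the ends of the spectrum was proved by Ding and Smart \cite{DS} and by Li and Zhang \cite{LZ}, after the work of Bourgain and Kenig \cite{BK} in the continuum. As far as we know, for $d\geq2$ absolute continuity of the Bernoulli density of states had not been established on any interval of the spectrum.\\

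Our main result (Theorem \ref{main}) is that {\em for $d\geq 2$ and every bounded, nonconstant i.i.d.\ potential, the density of states is absolutely continuous near both ends of the spectrum.} The mechanism is the following. Changing the potential at $x$ moves an eigenvalue by about $\psi(x)^2$, where $\psi$ is the eigenfunction. On the line, one expects a bounded number of sites at each order of magnitude of $\psi$, as in a Bernoulli convolution. In higher dimension one expects a whole surface of such sites, and their joint effect smooths the law of the eigenvalue at the corresponding scale. The difficulty is that, on a lattice, cancellations may cause $\psi$ to skip an order of magnitude along almost all of the surface. We exclude this by a Peierls argument.\\

The paper is organized as follows. Section 2 contains notation and elementary estimates. In Section 3 we show that a resonance can be removed by changing one site, in many distinguishable ways. We deduce a Wegner estimate in Section 4 and a lower bound for the distance between eigenvalues in Section 5. Section 6 contains the Peierls argument, and Section 7 the proof of the main theorem. In Section 8 we return to the lamplighter, with an arbitrary group of lamps.\\

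Several ideas come from earlier work. Section 4 is a multiscale analysis in the sense of \cite{FS,DK}. We prove these localization estimates because we need them in all dimensions and with stronger probability bounds than those of \cite{DS,LZ}; our claim of novelty concerns absolute continuity. Removing resonances one at a time, through a single influential site, is an idea of Imbrie \cite{Im}, who treated potentials taking many values. Smoothing by many distant sites was used by Chulaevsky \cite{Ch} for potentials of infinite range, where the size of each contribution is part of the model. Proving absolute continuity by summing errors over scales is familiar from the theory of Bernoulli convolutions \cite{Va,Ki}.

\section{Preliminaries and notation.}

Fix $d\geq2$. On $\Z^d$, $|x|$ is the maximum norm and $|x|_1$ is the $\ell^1$ norm. For a function $u$ we write $\|u\|_X=\max_X|u|$, and $\|u\|_2$ for the Euclidean norm. Let $V_x$, $x\in\Z^d$, be i.i.d., bounded and nonconstant. After adding a constant, the smallest and largest points in the support of their law are $0$ and $b>0$. Set $c_0=4d+b$ and
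\[
(Hu)(x)=(2d+V_x)u(x)-\sum_{y\sim x}u(y).
\]
The {\em density of states} is the measure $\nu(B)=\EE\langle\mathbf{1}_B(H)\delta_0,\delta_0\rangle$. The ends of its support are $0$ and $c_0$. For finite $\Lambda$, let $H_\Lambda$ be the restriction of the matrix $H$ to $\Lambda$, let $G_\Lambda(z)=(H_\Lambda-z)^{-1}$, and let $\nu_\Lambda$ be the expected normalized counting measure of the eigenvalues. Comparing moments, $\nu_\Lambda\to\nu$ weakly along growing cubes. Eigenvalues are counted with multiplicity, and eigenfunctions are real with $\|\psi\|_2=1$.

The first lemma is a case of the Bernoulli decomposition of \cite{AGKW}.

\begin{lemma}
There are $p\in(0,1)$ and $w>0$ such that we may write $V_x=V^0_x+w_x\omega_x$, where the triples $(V_x^0,w_x,\omega_x)$ are i.i.d., $\omega_x$ is Bernoulli$(p)$ and independent of $(V^0_x,w_x)$, $w_x\geq w$, and $0\leq V^0_x\leq b-w_x$.
\end{lemma}
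\begin{proof}
Let $q$ be the quantile function of $V_x$. If it has a jump, let $a\in(0,1)$ be a jump point. Otherwise choose $a$ so that the value $q(a)$ is taken only once. With $U$ uniform on $(0,1)$, put $p=1-a$, $V^0_x=q(aU)$ and $V_x^0+w_x=q(a+pU)$. Then $w_x$ is at least the jump in the first case, and at least $\min\{q(a)-q(a/2),\,q(a+p/2)-q(a)\}$ in the second.
\end{proof}

A {\em configuration} $v$ is the family of these triples. The {\em flip} $v^x$ is obtained by replacing $\omega_x$ with $1-\omega_x$. Given all the $V^0_y$ and $w_y$, a flip changes the probability of a configuration in a finite set by a bounded factor.

Positive constants $c,C$ depend only on $d$ and the law of $V_x$. We fix an integer $\ell_0$, large in terms of the same data, and put
\[
A=200d,\qquad \kappa=1/A,\qquad \delta=\ell_0^{-A}.
\]
All scales $\ell,L$ are integers $\geq\ell_0$. Before Section 7, the constants $c,C$ do not depend on $\ell_0$.

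A {\em rectangle of scale} $\ell$ is a product of $d$ integer intervals, each having between $\ell+1$ and $2\ell+1$ points. Such a rectangle $Q$ is $(\ell,E)$-{\em regular} if
\[
\|G_Q(E)\|\leq\exp(\ell^{1/8}),\qquad |G_Q(x,y;E)|\leq e^{-\sqrt\ell}\quad\text{for }|x-y|\geq\ell .
\]
We always work inside a rectangle $\Lambda$ of scale $L\geq\ell$. For $x\in\Lambda$, the set $Q_\ell(x)=\{y\in\Lambda:|y-x|\leq\ell\}$ is a rectangle of scale $\ell$. The site $x$ is $(\ell,E)$-{\em regular} if $Q_\ell(x)$ is so. It is $(\ell,E)$-{\em stable} if it is regular for $v$ and for every $v^y$. A union bound gives
\begin{equation}\label{stable}
\PP(x\text{ is not stable})\leq C\ell^d\,\PP(x\text{ is not regular}).
\end{equation}

\begin{lemma}\label{local}
Let $x$ be $(\ell,E)$-regular, $Q=Q_\ell(x)$ and $f=(H_\Lambda-E)u$. Then
\[
|u(x)-(G_Q(E)f)(x)|\leq e^{-\sqrt\ell/2}\|u\|_{Q_{\ell+1}(x)}.
\]
Moreover, $|(G_Q(E)h)(x)|\leq\exp(2\ell^{1/8})\|h\|_Q$ for every $h$.
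\end{lemma}
\begin{proof}
The function $(H_Q-E)(u|_Q)-f|_Q$ is supported on $\{y:|y-x|=\ell\}$ and is bounded by $2d\|u\|_{Q_{\ell+1}(x)}$. Both bounds now follow from the definition.
\end{proof}

Given integers $h_-<h_+$, we define the slabs
\[
X(R)=\{x\in\Lambda:h_-+R\leq x_1\leq h_+-R\},\qquad R\geq0.
\]

\begin{lemma}\label{decay}
Suppose that $|\Lambda|\leq e^\ell$, that all sites outside $\cC\subseteq\Lambda$ are $(\ell,E)$-regular, and that $z\in\mathbb{C}$ satisfies $|z-E|\leq2\exp(-\ell^{1/4})$. Let $f=(H_\Lambda-z)u$.
\begin{enumerate}
\item For all $x$, $|u(x)|\leq\exp(\ell^{1/4})\|f\|_\Lambda+e^{-\dist(x,\cC)/\ell}\|u\|_{\cC}$. If $f=0$ and $u\neq0$, every maximum point of $|u|$ lies in $\cC$.
\item If $X(0)\cap\cC=\emptyset$ and $R'\geq R+\ell+1$, then
\[
\|u\|_{X(R')}\leq\exp(\ell^{1/4})\|f\|_{X(R)}+e^{-(R'-R)/\ell}\|u\|_{X(R)}.
\]
\item The space $\mathcal{V}=\{h:(H_\Lambda-z)h=0\text{ outside }\cC\}$ has dimension $|\cC|$. The Euclidean distance from $u$ to $\mathcal{V}$ is at most $e^{2\ell}\|f\|_\Lambda$.
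\item At most $|\cC|$ eigenvalues of $H_\Lambda$ lie within $2e^{-\ell}$ of $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $(H_\Lambda-E)u=f+(z-E)u$, Lemma \ref{local} gives
\begin{equation}\label{step}
|u(y)|\leq\exp(2\ell^{1/8})\|f\|_{Q_\ell(y)}+e^{-4}\|u\|_{Q_{\ell+1}(y)},\qquad y\notin\cC.
\end{equation}
This proves the assertion on maximum points. Let $M=\max_ye^{-|x-y|/\ell}|u(y)|$. Either this maximum is attained in $\cC$, or \eqref{step} gives $M\leq\exp(2\ell^{1/8})\|f\|_\Lambda+e^{-2}M$. This proves 1. Applying \eqref{step} $\lfloor(R'-R)/(\ell+1)\rfloor$ times proves 2.

By 1, the restriction of $H_\Lambda-z$ to the functions vanishing on $\cC$ has least singular value at least $e^{-\ell}$. Its transpose is the map $h\mapsto((H_\Lambda-z)h)|_{\Lambda\setminus\cC}$, which therefore has a right inverse of norm at most $e^\ell$. This proves 3. Finally, let $u$ be a combination of the eigenfunctions in 4 which vanishes on $\cC$. Then 1, with $z=E$, gives $\|u\|_\Lambda\leq2\exp(\ell^{1/4}-\ell/2)\|u\|_\Lambda$, so $u=0$.
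\end{proof}

We only need the following well-known form of unique continuation. Put $K=2(c_0+1)$, and let $e_1,\dotsc,e_d$ be the unit vectors.

\begin{lemma}\label{cone}
Let $|z|\leq2$, $f=(H_\Lambda-z)u$ and $e=\pm e_1$. Suppose that $y,y+e\in\Lambda$, $u(y)\neq0$ and $|f(y+e)|\leq|u(y)|/2$. Then $|u(y')|\geq|u(y)|/K$ for some $y'\in\Lambda$ among $y+e$, $y+2e$ and $y+e\pm e_i$, $i\geq2$.
\end{lemma}
\begin{proof}
Solve the equation at $y+e$ for $u(y)$.
\end{proof}

A rectangle $Q$ of scale $\ell$ is {\em coercive} if $H_Q\geq\ell^{-1/8}$.

\begin{lemma}\label{coercive}
A rectangle $Q$ of scale $\ell$ is coercive with probability at least $1-\exp(-\ell^\kappa)$. If it is coercive and $0\leq E\leq\frac12\ell^{-1/8}$, then it is $(\ell,E)$-regular, and $G_Q(x,y;E)\geq c_0^{-2}$ whenever $x\sim y$.
\end{lemma}
\begin{proof}
Partition $Q$ into rectangles with sides between $\rho=\lfloor\ell^{1/(20d)}\rfloor$ and $2\rho$. With probability at least $1-|Q|(1-p)^{\rho^d}$, each of them contains a site where $\omega=1$, and hence $V\geq w$. Join the other sites of the rectangle to this one by paths. The Cauchy--Schwarz inequality gives $\|u\|_2^2\leq C\rho^{d+1}\langle H_Qu,u\rangle$, so $Q$ is coercive.

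The matrix $N=1-(H_Q-E)/c_0$ has nonnegative entries, equal to $1/c_0$ on edges, and $\|N\|\leq1-\ell^{-1/8}/(2c_0)$. The other assertions follow from $G_Q(E)=c_0^{-1}\sum_{n\geq0}N^n$, because $N^n(x,y)=0$ for $n<|x-y|$.
\end{proof}

\section{Removing a resonance by a single flip.}\label{secflip}

In this section the following deterministic data are fixed:
\begin{itemize}
\item a scale $\ell$ with $|\Lambda|\leq e^\ell$, and a set $\cC\subseteq\Lambda$ with $|\cC|\leq\ell^{d+3}$;
\item an energy $E_0\in[0,\delta]$, and a nonreal $z$ with $|z-E_0|\leq2e^{-\ell}$;
\item an interval $[h_-,h_+]$ in the first side of $\Lambda$, such that $X(0)\cap\cC=\emptyset$.
\end{itemize}
For integers $0\leq j\leq(h_+-h_-)/(3\ell^6)$ put $X_j=X(j\ell^6)$. Let $\cR_j$ be the event that all sites outside $\cC$ are $(\ell,E_0)$-regular and all sites outside $\cC\cup X_j$ are $(\ell,E_0)$-stable. These events decrease as $j$ grows.

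A function $u$ is $j$-{\em resonant} if $f=(H_\Lambda-z)u$ is supported in $X_j$ and $\|f\|_\Lambda\leq e^{-\ell^2}\|u\|_{X_j}$. Let $n_j(v)$ be the largest dimension of a space of $j$-resonant functions. It is nonincreasing in $j$. On $\cR_0$ we have $n_j\leq|\cC|$, since by Lemma \ref{decay} a resonant function vanishing on $\cC$ is zero. By part 2 of the same lemma, on $\cR_0$ every $j$-resonant function, $j\geq1$, satisfies
\begin{equation}\label{resdecay}
\|u\|_{X_j}\leq2e^{-\ell^5}\|u\|_{X_{j-1}},\qquad \|f\|_\Lambda\leq e^{-\ell^5}\|u\|_{X_{j-1}}.
\end{equation}
Taking $u=G_\Lambda(z)\delta_x$, we also see that
\begin{equation}\label{seen}
x\in X_j,\quad\operatorname{Im}G_\Lambda(x,x;z)\geq e^{\ell^2}\qquad\Longrightarrow\qquad n_j\geq1.
\end{equation}

For $v\in\cR_0$, restrict the space $\mathcal{V}$ of Lemma \ref{decay} to $X_j$. Let $\pi_j(y;v)$ be the diagonal entries of the orthogonal projection of $\ell^2(X_j)$ onto this restriction. Then
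\begin{equation}\label{leverage}
\sum_{y\in X_j}\pi_j(y;v)\leq|\cC|,\qquad |h(y)|^2\leq\pi_j(y;v)\sum_{X_j}|h|^2\quad(h\in\mathcal{V}).
\end{equation}

\begin{lemma}\label{oneflip}
Let $1\leq j<k$, $v\in\cR_k$ and $n_j(v)=n_{j+1}(v)\geq1$. There are a set $Y\subseteq X_j$, weights $q(y)\geq0$ with $\sum_Yq(y)\geq\frac12$, and sites $x(y)\in X_j$ with $|x(y)-y|\leq2\ell^3$, such that for each $y\in Y$ the configuration $v'=v^{x(y)}$ satisfies
\[
v'\in\cR_j,\qquad n_{j-1}(v')>n_{j+1}(v'),\qquad q(y)\leq16\,\pi_j(y;v').
\]
\end{lemma}
\begin{proof}
Put $m=n_j(v)$. Choose a $(j+1)$-resonant $u$ with $\|u\|_{X_j}=1$, and let $f=(H_\Lambda-z)u$. By \eqref{resdecay} and Lemma \ref{decay},
\[
\|f\|_\Lambda\leq e^{-\ell^5},\qquad\|u\|_{X'}\leq2e^{-\ell^2},\qquad\text{where }X'=X(j\ell^6+\ell^3).
\]
Set $Y=\{y\in X_j:|u(y)|\geq e^{-\ell}\}$ and $q(y)=|u(y)|^2/\sum_{X_j}|u|^2$. The weight outside $Y$ is at most $e^{-\ell}$, and $Y\cap X'=\emptyset$. Starting from $y\in Y$, apply Lemma \ref{cone} towards the middle of the slab until $X'$ is reached. This gives a site $x=x(y)$ with $|x-y|\leq2\ell^3$ and
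\[
e^{-\ell^4}\leq e^{-\ell}K^{-\ell^3}\leq|u(x)|\leq2e^{-\ell^2}.
\]
Since $Q_\ell(x)\subseteq X_j\setminus X_k$, we have $v'\in\cR_j$. Let $H'$ be the operator of $v'$.

If $h$ is $j$-resonant for $v$, then $(H'-z)h$ is supported in $X_j$ and bounded by $(1+b)\|h\|_{X_j}$. By \eqref{resdecay}, $h$ is $(j-1)$-resonant for $v'$. Hence $n_{j-1}(v')\geq m$.

Suppose that $v'$ has an $m$-dimensional space $U'$ of $(j+1)$-resonant functions. For $u'\in U'$ and $f'=(H'-z)u'$, the symmetry of $H_\Lambda$ and \eqref{resdecay} give
\[
w_x|u(x)u'(x)|=\Bigl|\sum fu'-\sum uf'\Bigr|\leq2|\Lambda|e^{-\ell^5}\|u'\|_{X_j}.
\]
Thus $|u'(x)|\leq e^{-\ell^5/2}\|u'\|_{X_j}$. For $h=au+u'$, evaluation at $x$ yields
\[
|a|e^{-\ell^4}\leq\|h\|_{X_j}+e^{-\ell^5/2}(\|h\|_{X_j}+|a|).
\]
So $|a|$ and $\|u'\|_{X_j}$ are at most $5e^{\ell^4}\|h\|_{X_j}$; in particular $u\notin U'$. Moreover,
\[
(H_\Lambda-z)h=af+f'\pm w_xu'(x)\delta_x
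\]
is supported in $X_j$ and bounded by $e^{-\ell^2}\|h\|_{X_j}$. Then $n_j(v)\geq m+1$, a contradiction. Hence $n_{j+1}(v')<m$.

Finally, $\|(H'-z)u\|_\Lambda\leq Ce^{-\ell^2}$. By Lemma \ref{decay} there is $h\in\mathcal{V}(v')$ with $\|u-h\|_2\leq e^{-\ell}/2$. Then $|u(y)|\leq2|h(y)|$ and $\sum_{X_j}|h|^2\leq4\sum_{X_j}|u|^2$. Now apply \eqref{leverage}.
\end{proof}

\begin{proposition}\label{flip}
Let $k-i\geq\ell^{9d}$, and let $\mathcal{A}$ be an event contained in $\cR_k\cap\{n_k\geq1\}$. Suppose that the event $\mathcal{B}$ contains every $v^x$, with $v\in\mathcal{A}$ and $x\in X_i$, which lies in $\cR_i\cap\{n_i\geq1\}$. Then
\[
\PP(\mathcal{A})\leq\frac{\ell^{9d}}{k-i}\,\PP(\mathcal{B}).
\]
\end{proposition}
\begin{proof}
Condition on all the $V^0_x$ and $w_x$. For $v\in\mathcal{A}$, at least $k-i-1-|\cC|\geq(k-i)/2$ indices $i<j<k$ satisfy $n_j(v)=n_{j+1}(v)$. For each of them and each $y\in Y$, send the weight $q(y)$ from $v$ to $v^{x(y)}\in\mathcal{B}$. Every $v\in\mathcal{A}$ sends at least $(k-i)/4$.

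A configuration $v'$ receives weight only for the at most $2|\cC|$ indices $j$ with $n_{j-1}(v')>n_{j+1}(v')$. Given $j$ and $y$, there are at most $(5\ell^3)^d$ choices for the flipped site, and this site determines $v$. By \eqref{leverage}, $v'$ receives at most $32|\cC|^2(5\ell^3)^d\leq C\ell^{5d+6}$. To conclude, recall that a flip changes probabilities by a bounded factor, and that $5d+6<9d$.
\end{proof}

\section{A Wegner estimate.}

\begin{proposition}\label{wegner}
Let $\Lambda$ be a rectangle of scale $L\geq\ell_0$.
\begin{enumerate}
\item For $E\in[0,\delta]$, $\Lambda$ is $(L,E)$-regular with probability at least $1-\exp(-L^\kappa)$.
\item If $L>\ell_0^A$ and $E\in[0,\delta]$, then
\[
\PP\bigl(\dist(E,\sigma(H_\Lambda))\leq2\exp(-L^{1/8})\bigr)\leq\tfrac12\exp(-L^\kappa).
\]
\item If $L>\ell_0^A$, then outside an event of probability at most $\frac12\exp(-L^\kappa)$, the rectangle $\Lambda$ is $(L,E)$-regular for all $E\in[0,\delta]$ such that $\dist(E,\sigma(H_\Lambda))\geq\exp(-L^{1/8})$.
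\end{enumerate}
\end{proposition}
\begin{proof}
For $L\leq\ell_0^A$, part 1 follows from Lemma \ref{coercive}. For larger $L$ it follows from 2 and 3. We prove these by induction, using 1 at the scale $\ell=\lceil L^\kappa\rceil$.

Call $\Lambda$ {\em tame} if, for every $E_0\in e^{-\ell}\Z\cap[0,\delta]$, the sites which are not $(\ell,E_0)$-stable lie in a union $\cC$ of $\ell^2$ sets $Q_{2\ell}(x)$. If this fails, then for some $E_0$ there are $\ell^2$ unstable sites at mutual distances greater than $2\ell$. By independence and \eqref{stable}, the probability of failure is at most
\[
2e^\ell\bigl(C|\Lambda|\ell^d\exp(-\ell^\kappa)\bigr)^{\ell^2}\leq e^{-2\ell}.
\]
Note that $|\cC|\leq\ell^{d+3}$, and that each coordinate takes at most $5\ell^3$ values on $\cC$. Given $E$, we fix a grid point $E_0$ with $|E-E_0|\leq e^{-\ell}$.

To prove 3, suppose that $\Lambda$ is tame, $\|G_\Lambda(E)\|\leq\exp(L^{1/8})$ and, say, $y_1-x_1\geq L$. Strictly between $x$ and $y$ there is a slab of width at least $L/\ell^4$ which avoids $\cC$. Put $u=G_\Lambda(E)\delta_x$ and $u'=G_\Lambda(E)\delta_y$. By Lemma \ref{decay}, both are bounded by $\exp(L^{1/8}-L/(4\ell^5))$ in the middle third of the slab. Cut $\Lambda$ there, and sum $u'(H_\Lambda-E)u-u(H_\Lambda-E)u'$ over the part containing $x$. The sum equals $u'(x)=G_\Lambda(x,y;E)$, and only the edges across the cut contribute to it. Hence $|G_\Lambda(x,y;E)|\leq e^{-\sqrt L}$.

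To prove 2, put $\eta=2\exp(-L^{1/8})$, $z=E+i\eta$ and $h=\lfloor L^{1/10}\rfloor$. Suppose that $\Lambda$ is tame and has an eigenpair $(\lambda,\psi)$ with $|\lambda-E|\leq\eta$. Let $o$ be a maximum point of $|\psi|$. On one side of $o_1$ and within distance $h$ of it, choose an interval $[h_-,h_+]$ in the first side of $\Lambda$, of length at least $h/\ell^4$, whose slab avoids $\cC$. Then
\[
k=\lfloor(h_+-h_-)/(3\ell^6)\rfloor\geq2\ell^{9d+4}.
\]
Lemma \ref{cone} gives $x\in X_k$ with $|\psi(x)|\geq K^{-h}|\Lambda|^{-1/2}$. Therefore
\[
\operatorname{Im}G_\Lambda(x,x;z)\geq\psi(x)^2/(2\eta)\geq e^{\ell^2},
\]
and by \eqref{seen} the event $\cR_k\cap\{n_k\geq1\}$ occurs. For fixed $\cC$ and $h_\pm$, apply Proposition \ref{flip} $\ell^4$ times, lowering the index by $2\ell^{9d}$ each time. This shows that the event has probability at most $2^{-\ell^4}$. There are at most $|\Lambda|^{\ell^2+2}\leq e^{2\ell^3}$ choices for $\cC$ and $h_\pm$. So the probability in 2 is at most $e^{-2\ell}+e^{2\ell^3}2^{-\ell^4}\leq\frac12e^{-\ell}$.
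\end{proof}

\begin{corollary}\label{onecore}
Fix $B$, let $\ell$ be large and let $\ell\leq L\leq\ell^B$. With probability at least $1-\exp(-\ell^{\kappa/2})$, for every $E\in[0,\delta]$ any two sites of $\Lambda$ which are not $(\ell,E)$-stable are at distance at most $2\ell$.
\end{corollary}
\begin{proof}
Let $Q,Q'$ be disjoint rectangles of scale $\ell$, both irregular at some $E\in[0,\delta]$. Outside the exceptional events in part 3 above, both have an eigenvalue within $\exp(-\ell^{1/8})$ of $E$. Given the configuration in $Q$, apply part 2 to $Q'$ at the points $\min\{\lambda,\delta\}$, $\lambda\in\sigma(H_Q)$. The probability that such an $E$ exists is thus at most $C\ell^d\exp(-\ell^\kappa)$. Allowing one flip in each rectangle, and summing over pairs of sites, costs a factor $C\ell^{2d}|\Lambda|^2$.
\end{proof}

\section{Separation of the eigenvalues.}

\begin{proposition}\label{spacing}
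Fix $a,P>0$, and let $\Lambda$ be a rectangle of large scale $L$. With probability at least $1-L^{-P}$, any two eigenvalues of $H_\Lambda$ in $[0,\delta]$ differ by more than $\exp(-L^a)$.
\end{proposition}
\begin{proof}
We may assume that $a\leq\frac12$. Put $N=\lceil4(P+2d+1)/a\rceil$ and $\ell=\lfloor L^{a/(80dN)}\rfloor$. For $0\leq n\leq N$ define
\[
k_n=\lfloor L^{a/2}\rfloor\ell^{3n},\qquad\eta_n=\exp(-k_n\ell^7),\qquad\rho_n=e^{-\ell}+\sum_{n\leq m<N}\eta_m.
\]
Then $\eta_N\geq\exp(-L^a)$ and $\rho_0\leq\frac32e^{-\ell}$.

Fix $E_0\in e^{-\ell}\Z\cap[0,\delta]$ and $\cC=Q_{2\ell}(o)$, where $o\in\Lambda$. Let $X(0)$ be a slab of width $\lfloor L/3\rfloor$ adjacent to $\cC$. Let $\mathcal{D}_n$ be the event that $\cR_{k_n}$ holds and that some eigenvalue within $\rho_n$ of $E_0$ has another eigenvalue within distance $\eta_n$. We claim that
\begin{equation}\label{recursion}
\PP(\mathcal{D}_n)\leq L^{-a/4}\,\PP(\mathcal{D}_{n-1}),\qquad1\leq n\leq N.
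\end{equation}

For $|E-E_0|\leq\rho_n+\eta_n$, put $z=E+i\eta_n$ and $I=[E-2\eta_n,E+2\eta_n]$. Let $\mathcal{A}(E)$ be the event that $\cR_{k_n}$ holds and $I$ contains at least two eigenvalues. Let $\mathcal{B}(E)$ be the event that $\mathcal{D}_{n-1}$ holds and $I$ contains at least one eigenvalue.

Take $v\in\mathcal{A}(E)$, with orthogonal eigenfunctions $\psi_1,\psi_2$ for two eigenvalues in $I$. Since $|\psi_1|$ has its maximum in $\cC$, Lemma \ref{cone} gives $y\in X_{k_n}$ with $|\psi_1(y)|\geq K^{-2k_n\ell^6}|\Lambda|^{-1/2}$. Then $\operatorname{Im}G_\Lambda(y,y;z)\geq\psi_1(y)^2/(5\eta_n)\geq e^{\ell^2}$, and \eqref{seen} applies with $j=k_n$.

Now flip a site $x\in X_{k'}$, where $k'=\lfloor k_n/2\rfloor\geq k_{n-1}$. By Lemma \ref{decay}, $|\psi_1(x)|$ and $|\psi_2(x)|$ are at most $\exp(-k_{n-1}\ell^8/3)$. So the new operator $H'$ satisfies $\|(H'-E)u\|_2\leq\frac12\eta_{n-1}\|u\|_2$ on the span of $\psi_1,\psi_2$. It therefore has two eigenvalues within $\eta_{n-1}/2$ of $E$. By interlacing under a perturbation of rank one, it still has an eigenvalue in $I$. Hence $v^x\in\mathcal{B}(E)$ as soon as $v^x\in\cR_{k'}$. Proposition \ref{flip} and part 4 of Lemma \ref{decay} give
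\[
2\eta_n\PP(\mathcal{D}_n)\leq\int\PP(\mathcal{A}(E))\,dE\leq\frac{2\ell^{9d}}{k_n}\int\PP(\mathcal{B}(E))\,dE\leq\frac{8\ell^{9d}}{k_n}\,\eta_n|\cC|\,\PP(\mathcal{D}_{n-1}).
\]
This proves \eqref{recursion}.

Each eigenvalue is within $\rho_0$ of at most four grid points. Thus the sum of $\PP(\mathcal{D}_0)$ over $E_0$ and $o$ is at most $4|\Lambda|^2$. If the conclusion of the proposition fails and that of Corollary \ref{onecore} holds, then $\mathcal{D}_N$ occurs for some $E_0$ and $o$. So the probability of failure is at most $4|\Lambda|^2L^{-Na/4}+\exp(-\ell^{\kappa/2})\leq L^{-P}$.
\end{proof}

\section{The level sets of an eigenfunction.}

From now on $t$ is a large integer, $L=t^5$ and $\Lambda=[-L,L]^d\cap\Z^d$. Put $\ell_k=\ell_0^{2^k}$, and let $s$ be the largest of these scales not exceeding $t^{1/(100d)}$. Thus $t$ and $|\Lambda|$ are bounded by fixed powers of $s$. Set
\[
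g=\exp(-s^{1/4}),\qquad\mathcal{E}=e^{-s}\Z\cap[0,\delta/2].
\]
A configuration is {\em typical} if the conclusion of Corollary \ref{onecore} holds at scale $s$, and any two eigenvalues in $[0,\delta]$ differ by at least $g$. By Corollary \ref{onecore} and Proposition \ref{spacing}, this has probability at least $1-t^{-4}$.

The {\em centre} $o$ of an eigenpair $(\lambda,\psi)$ is the first maximum point of $|\psi|$ in some fixed order. Suppose that the configuration is typical, $\lambda,E\in[0,\delta]$ and $|\lambda-E|\leq e^{-s}$. By Lemma \ref{decay}, $o$ is not $(s,E)$-regular. Hence
\begin{equation}\label{localized}
\text{all sites outside $Q_{2s}(o)$ are $(s,E)$-stable},\qquad|\psi(x)|\leq e^{2-|x-o|/s}.
\end{equation}
The eigenpair is {\em interior} if $\dist(o,\Z^d\setminus\Lambda)>t^2$. Otherwise, at least half of the mass of $\psi^2$ lies within $2t^2$ of the boundary. By Bessel's inequality, in a typical configuration
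\begin{equation}\label{boundary}
\#\{\text{eigenvalues in $[0,\delta]$ which are not interior}\}\leq Ct^{-3}|\Lambda|.
\end{equation}

\begin{lemma}\label{compare}
Let $H,H'$ be two realizations of $H_\Lambda$, whose potentials $V,V'$ agree outside a set $T$. Let $(\lambda,\psi)$ and $(\lambda',\psi')$ be eigenpairs of $H$ and $H'$, with $\lambda,\lambda'$ within $2e^{-s}$ of $E\in\mathcal{E}$. Suppose that $\|\psi'\|_T\leq e^{-s}$, and that the other eigenvalues of $H'$ are at distance at least $g/2$ from $\lambda'$. Put
\[
f=(V'-V)\psi,\qquad u=\psi-\langle\psi,\psi'\rangle\psi',
\]
and denote by $G'$ the Green functions of $V'$ at energy $E$. Then $\|u\|_2\leq4\|f\|_2/g$. Moreover:
\begin{enumerate}
\item if $y$ is $(s,E)$-regular for $V'$, then
\[
|u(y)-(G'_{Q_s(y)}f)(y)|\leq e^{-\sqrt s/3}\|f\|_\Lambda;
\]
\item if $y$ is $(\ell_k,E)$-regular for $V'$ for all $\ell_k\leq s$, then
\[
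|u(y)-(G'_{Q_{\ell_0}(y)}f)(y)|\leq\tfrac12c_0^{-2}\|f\|_\Lambda.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We have $(H'-\lambda)\psi=f$. Projecting away from $\psi'$ gives $(H'-\lambda)u=f-\langle f,\psi'\rangle\psi'$, and the bound on $\|u\|_2$ follows. Furthermore,
\[
(H'-E)u-f=(\lambda-E)u-\langle f,\psi'\rangle\psi'
\]
is bounded by $e^{-s/2}\|f\|_\Lambda$. Thus 1 follows from Lemma \ref{local}.

For 2, put $u_k=G'_{Q_{\ell_k}(y)}f$. Lemma \ref{local}, applied inside $Q_{\ell_{k+1}}(y)$, gives
\[
|u_{k+1}(y)-u_k(y)|\leq e^{-\sqrt{\ell_k}/2}(3\ell_k^2)^d\exp(\ell_k^{1/4})\|f\|_\Lambda.
\]
The sum of these coefficients is less than $\frac14c_0^{-2}$, because $\ell_0$ is large.
\end{proof}

A site $y$ is $E$-{\em good} if $Q_{\ell_0}(y)$ is coercive and $y$ is $(\ell_k,E)$-stable for all $\ell_k\leq s$.

Put $D=\ell_0^{3d}$, and tile $\Z^d$ by translates of $[-D,D]^d$, called {\em blocks}. The blocks form a copy of $\Z^d$. The {\em enlargement} of a block is the concentric cube of radius $4dD$. A block is $E$-{\em clean} if all sites of its enlargement are $E$-good. An {\em animal} is a connected set of $n=\lfloor\sqrt t\rfloor$ blocks whose enlargements lie in $\Lambda$. There are at most $C^n|\Lambda|$ animals.

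\begin{lemma}\label{animals}
With probability at least $1-t^{-4}$, for every $E\in\mathcal{E}$ every animal contains at least $n/2$ blocks which are $E$-clean.
\end{lemma}
\begin{proof}
Fix $E$. Call a site $y$ $k$-{\em bad} if it is not $(\ell_k,E)$-stable, or if $k=0$ and $Q_{\ell_0}(y)$ is not coercive. By \eqref{stable}, Lemma \ref{coercive} and Proposition \ref{wegner}, this has probability at most $C\ell_k^d\exp(-\ell_k^\kappa)$.

Suppose that an animal violates the statement. For some $k$ with $\ell_k\leq s$, more than $2^{-k-2}n$ of its enlargements contain a $k$-bad site. A cube of radius $2\ell_k$ meets at most $(C\ell_k)^d$ enlargements. So we can select $m=\lceil n/\ell_k^{2d}\rceil$ of these sites at mutual distances greater than $2\ell_k$.

List the corresponding blocks along a tour of a spanning tree of the animal. In block units, the increments of this list have total $\ell^1$ length at most $2n$. The number of such lists is at most
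\[
|\Lambda|\,2^{dm}\binom{2n+dm}{dm}\leq|\Lambda|(C\ell_k^{2d})^{dm},
\]
and there are at most $(CD)^{dm}$ choices for the sites. By independence, the probability is at most $|\Lambda|(\ell_k^C\exp(-\ell_k^\kappa))^m\leq|\Lambda|e^{-m}$. Since $m\geq t^{1/3}$ and $|\mathcal{E}|\leq e^s$, we may sum over $k$ and $E$.
\end{proof}

Set $K_1=\max\{c_0,\,4c_0^2/w\}$. It is essential that this constant does not depend on $t$.

\begin{proposition}\label{levels}
Fix $\theta\in[2^{-t},2^{-t/2}]$. With probability at least $1-t^{-3}$, the configuration is typical and the following holds. For every $E\in\mathcal{E}$ and every interior eigenpair $(\lambda,\psi)$ with centre $o$ and $|\lambda-E|\leq e^{-s}$, there are at least $t^{1/3}$ sites $x$ such that
\begin{equation}\label{window}
x\text{ is $E$-good},\qquad|x-o|\geq t^{3/4},\qquad\theta<|\psi(x)|\leq K_1\theta.
\end{equation}
\end{proposition}
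\begin{proof}
Suppose that the configuration is typical, that the conclusion of Lemma \ref{animals} holds, and that the statement fails for $E$ and $(\lambda,\psi)$. Call a site {\em high} if $|\psi|>\theta$ there. Call a block high if it contains a high site.\\

{\em Step 1: a piece of the interface.} By \eqref{localized}, all high sites are within distance $ts$ of $o$. By Lemma \ref{cone}, a chain of high sites with steps of length at most $2$ leads from $o$ to a site $x$ with $x_1-o_1\geq ct$.

Say that two blocks {\em touch} if they are at distance $1$ in the maximum norm. Let $\mathcal{K}$ be the component of the block of $o$ among the high blocks, for this relation. Its {\em exterior boundary} consists of the blocks outside $\mathcal{K}$ which touch $\mathcal{K}$ and are joined to infinity by a nearest-neighbour path avoiding $\mathcal{K}$. For $d\geq2$, the exterior boundary of any finite set connected by touching is connected; see \cite[Lemma 2.23]{Ke} or \cite{Ti}.

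No block of the exterior boundary is high. The boundary contains blocks beyond both ends of $\mathcal{K}$ in the first coordinate. So it contains an animal through the right one, and all the enlargements in this animal are at distance at least $t^{3/4}$ from $o$.

Among the $E$-clean blocks of the animal, choose at least $cn$ whose enlargements are at mutual distances greater than $2\ell_0$. Fewer than $t^{1/3}$ of these enlargements contain a site satisfying \eqref{window}. Hence there are $m=\lfloor cn/2\rfloor$ of them in which every high site satisfies $|\psi|>K_1\theta$.\\

{\em Step 2: many cancellations on a sphere.} Consider one of these $m$ blocks, and place the origin at its centre. Let $\rho$ be the least value of $|x|_1$ on high sites. Then $D<\rho\leq4dD$. Take a high site $x$ with $|x|_1=\rho$. After permuting and reflecting the coordinates, $x_1\geq\rho/d$.

The site $y=x-e_1$ is not high. If $x$ were its only high neighbour, the eigenvalue equation at $y$ would give $|\psi(x)|\leq c_0\theta$, which is false. If $x_1\geq2$, the other high neighbour must have $\ell^1$ norm $\rho$ and first coordinate $x_1-1$. Repeating the argument, we find at least $D/d$ high sites on the sphere $\{|x|_1=\rho\}$. At least $\sqrt D$ of them lie in one coset of $2\ell_0\Z^d$.

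Let $T$ be the union, over the $m$ blocks, of the {\em whole} intersection of the sphere with the chosen coset. For $x\in T$, choose by a fixed rule a neighbour $y(x)$ inside the sphere. Note that $Q_{\ell_0}(y(x))\cap T=\{x\}$. The data $(E,T,y(\cdot))$ are determined by $E$, the $m$ blocks, and a radius and a coset for each block. So they have at most $e^s|\Lambda|C^nD^{2m}$ possible values.

We have shown that, for one of these values, the following event $\mathcal{P}$ occurs. All the $y(x)$ are $E$-good, and there is an eigenpair $(\lambda,\psi)$ such that:
\begin{itemize}
\item $|\lambda-E|\leq e^{-s}$, and the other eigenvalues are at distance at least $g$ from $\lambda$;
\item $\|\psi\|_T\leq e^{-s}$, and $|\psi(y(x))|\leq\theta$ for all $x\in T$;
\item $|\psi(x)|>K_1\theta$ for at least $m\sqrt D$ sites $x\in T$.
\end{itemize}

{\em Step 3: the cancellations determine the potential.} Fix the data, and condition on everything except $\omega|_T$. Suppose that both $v$ and $v'$ belong to $\mathcal{P}$, and use the notation of Lemma \ref{compare}. Choose $x\in T$ with $|f(x)|=\|f\|_\Lambda$, and put $y=y(x)$. Lemma \ref{coercive} gives
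\[
|(G'_{Q_{\ell_0}(y)}f)(y)|=G'_{Q_{\ell_0}(y)}(y,x)\,|f(x)|\geq c_0^{-2}\|f\|_\Lambda.
\]
On the other hand, $|u(y)|\leq|\psi(y)|+|\psi'(y)|\leq2\theta$. By part 2 of Lemma \ref{compare},
\[
\|(V'-V)\psi\|_\Lambda\leq4c_0^2\theta\leq wK_1\theta.
\]
Thus $v'$ agrees with $v$ wherever $|\psi|>K_1\theta$.

Keeping $v$ fixed and letting $v'$ vary, we obtain $\PP(\mathcal{P})\leq\max\{p,1-p\}^{m\sqrt D}$. Since $D$ is large, the sum over all the data is at most $e^s|\Lambda|e^{-n}\leq t^{-4}$.
\end{proof}

\begin{remark}
{\rm The connectedness of the exterior boundary and the chain along the sphere are the two steps of the argument which have no analogue for $d=1$.}
\end{remark}

\section{Absolute continuity of the density of states.}

Let $\Phi$ be a Schwartz function whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Write $h_r(\lambda)=r^{-1}h(\lambda/r)$, and put $\varphi=\Phi_1-\Phi_2$. Then $\varphi_r=\Phi_r-\Phi_{2r}$, and $\widehat\varphi$ is supported in $\{\frac12\leq|\xi|\leq2\}$.

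\begin{lemma}\label{fourier}
For every $c_1>0$ there is $\rho\in(0,1)$ with the following property. Let $\mu$ be the law of a finite sum $\sum\beta_x\omega_x$, where the $\beta_x$ are real constants and at least $m\geq1$ of them satisfy $c_1r\leq|\beta_x|\leq r$. Then $\|\varphi_r*\mu\|_{L^1}\leq Cm\rho^{m-1}$.
\end{lemma}
\begin{proof}
We may take $r=1$ and keep only these $m$ terms, since convolution with a probability measure does not increase the norm. On the support of $\widehat\varphi$, each factor $1-p+pe^{-i\beta_x\xi}$ of $\widehat\mu$ has modulus at most some $\rho<1$. So $|\widehat\mu|\leq\rho^m$ and $|\widehat\mu'|\leq m\rho^{m-1}$ there. Now use $\|h\|_{L^1}\leq C(\|\widehat h\|_{L^2}+\|\widehat h'\|_{L^2})$.
\end{proof}

We keep the notation of Section 6 and set $r=2^{-t}$. For $E\in\mathcal{E}$, let $\zeta_E(\lambda)=\max\{0,1-e^s|\lambda-E|\}$. The function $\zeta=\sum_E\zeta_E$ takes values in $[0,1]$, equals $1$ on $[0,\delta/3]$, and vanishes on $[\delta,\infty)$.

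\begin{proposition}\label{smooth}
For large $t$, $\|\varphi_r*(\zeta\nu_\Lambda)\|_{L^1}\leq Ct^{-3}$.
\end{proposition}
\begin{proof}
We have to bound the norm of
\begin{equation}\label{target}
\frac1{|\Lambda|}\sum_{E\in\mathcal{E}}\EE\sum_{\lambda\in\sigma(H_\Lambda)}\zeta_E(\lambda)\,\varphi_r(\,\cdot-\lambda).
\end{equation}
Independently of the configuration, mark each site of $\Lambda$ with probability $s^{-d}$. Let $F$ be the set of marked sites with no other marked site within distance $2s$. Also take an independent number $\Theta$, uniform in $[r,2r]$.\\

{\em Step 1: the eigenvalue as a function on a cube.} Fix $E\in\mathcal{E}$. Let $\cC_E$ be the set of sites which fail to be $(s,E)$-regular for some value of $\omega|_F$. Each $Q_s(x)$ contains at most one point of $F$, so no site of $\cC_E$ is $(s,E)$-stable. Put
\[
F_E=\{x\in F:\dist(x,\cC_E)\geq s^3\}.
\]
This set does not depend on $\omega|_F$. Condition on everything except $\omega|_{F_E}$. What remains is the product measure on $\Omega=\{0,1\}^{F_E}$.

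Call $\Omega$ {\em active} if, for some $\omega^0\in\Omega$, there is an eigenvalue $\lambda^0$ within $e^{-s}$ of $E$ and at distance at least $g$ from the other eigenvalues. Assume this until Step 4.

By Lemma \ref{decay}, for any $\omega\in\Omega$ the eigenfunctions with eigenvalue within $g$ of $E$ are bounded by $e^{-s^2}$ on $F_E$. On their span, a change of $\omega$ therefore perturbs the operator by at most $e^{-s^2/2}$ in norm. Comparing $\omega$ and $\omega^0$ in both directions, we see that each $\omega$ has exactly one eigenvalue $\lambda(\omega)$ within $3g/4$ of $E$, and that
\begin{equation}\label{osc}
|\lambda(\omega)-\lambda^0|\leq e^{-s^2/2}.
\end{equation}
Lemma \ref{compare} applies to any two points of $\Omega$. In particular, the signs of the eigenfunctions can be chosen so that all their inner products lie in $[1-e^{-s},1]$.\\

{\em Step 2: distinct sites hardly interact.} For $x\in F_E$, let $\beta_x(\omega)$ be the value of $\lambda$ at $\omega_x=1$ minus its value at $\omega_x=0$. If $\psi,\psi'$ are the eigenfunctions of $\omega$ and $\omega^x$, then
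\begin{equation}\label{influence}
\beta_x(\omega)=w_x\psi(x)\psi'(x)/\langle\psi,\psi'\rangle.
\end{equation}
Part 1 of Lemma \ref{compare} and Lemma \ref{local} give, for $y\in F_E\setminus\{x\}$,
\begin{equation}\label{twosites}
\begin{split}
|\psi'(x)|&\leq\exp(s^{1/4})|\psi(x)|,\\
|\psi'(y)-\psi(y)|&\leq Ce^{-\sqrt s/3}\bigl(|\psi(x)|+|\psi(y)|\bigr).
\end{split}
\end{equation}
The same bounds hold with $\psi$ and $\psi'$ exchanged. Hence $\psi(x)^2\leq C\exp(s^{1/4})|\beta_x(\omega)|$.

Consider the four configurations obtained by varying $\omega_x$ and $\omega_y$. Let $M$ be the largest modulus of their eigenfunctions on $\{x,y\}$. By \eqref{influence} and \eqref{twosites},
\[
\begin{split}
M^2&\leq C\exp(5s^{1/4})\max\{|\beta_x(\omega)|,|\beta_y(\omega)|\},\\
|\beta_x(\omega^y)-\beta_x(\omega)|&\leq Ce^{-\sqrt s/3}M^2.
\end{split}
\]
Therefore
\begin{equation}\label{cross}
|\beta_x(\omega^y)-\beta_x(\omega)|\leq e^{-\sqrt s/4}\max\{|\beta_x(\omega)|,|\beta_y(\omega)|\}.
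\end{equation}
This is trivially true also for $y=x$.\\

{\em Step 3: subcubes on which the eigenvalue is almost affine.} Put
\[
U(\omega)=\{x\in F_E:|\beta_x(\omega)|\leq\Theta\},\qquad\varepsilon=2|\Lambda|e^{-\sqrt s/4}.
\]
Let $\Omega(\omega)$ be the set of $\omega'\in\Omega$ which agree with $\omega$ outside $U(\omega)$. Flip sites of $U(\omega)$ one at a time. By \eqref{cross} and induction, after $j$ flips each $|\beta_x|$ is at most $(1+e^{-\sqrt s/4})^j\max\{|\beta_x(\omega)|,\Theta\}$. It follows that, for $\omega'\in\Omega(\omega)$ and $x\in F_E$,
\begin{equation}\label{frozen}
|\beta_x(\omega')-\beta_x(\omega)|\leq\varepsilon\max\{|\beta_x(\omega)|,\Theta\}.
\end{equation}
Consequently,
\begin{equation}\label{affine}
\Bigl|\lambda(\omega')-\lambda(\omega)-\sum_{x\in U(\omega)}\beta_x(\omega)(\omega'_x-\omega_x)\Bigr|\leq2|\Lambda|\varepsilon r.
\end{equation}

Let $c_1>0$ be a constant, to be fixed in Step 4. Call $\omega$ {\em rich} if $\Omega$ is active and:
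\begin{itemize}
\item no ratio $|\beta_x(\omega)|/\Theta$ lies in $[1-2\varepsilon,1+2\varepsilon]$;
\item at least $\log^2t$ sites $x\in F_E$ satisfy $c_1r\leq|\beta_x(\omega)|\leq r$.
\end{itemize}
For rich $\omega$, \eqref{frozen} shows that $U$ is constant on $\Omega(\omega)$. So the subcubes of two rich points are equal or disjoint.

The map $\lambda\mapsto\varphi_r(\cdot-\lambda)$ has Lipschitz constant $C/r$ with values in $L^1$. By \eqref{osc}, \eqref{affine} and Lemma \ref{fourier} with $m=\lceil\log^2t\rceil$, for rich $\omega$ we get
\[
\bigl\|\EE[\zeta_E(\lambda)\varphi_r(\cdot-\lambda)\mid\Omega(\omega)]\bigr\|_{L^1}\leq C\bigl(e^{s-s^2/2}+|\Lambda|\varepsilon+m\rho^{m-1}\bigr)\leq t^{-3}.
\]
On each of these subcubes there is an eigenvalue within $2e^{-s}$ of $E$. So their probabilities, summed over $E$, add up to at most $5|\Lambda|$. Their contribution to \eqref{target} has norm at most $5t^{-3}$.\\

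{\em Step 4: most eigenvalues are covered.} Suppose that $\Omega$ is active and that $x\in F_E$ is $E$-good. Then $x$ is regular at all scales $\ell_k\leq s$, for both $\omega$ and $\omega^x$. Part 2 of Lemma \ref{compare}, used in both directions, gives $c|\psi(x)|\leq|\psi'(x)|\leq C|\psi(x)|$. By \eqref{influence},
\[
c\,\psi(x)^2\leq|\beta_x(\omega)|\leq C\psi(x)^2,
\]
with constants independent of $t$. We can therefore choose constants $c_1,c_2\in(0,1)$ such that, for $\theta=c_2\sqrt r$, every $x\in F_E$ satisfying \eqref{window} has $c_1r\leq|\beta_x(\omega)|\leq r$.

Now fix a configuration for which Proposition \ref{levels} holds with this $\theta$. Fix an interior eigenvalue $\lambda$, and $E$ with $\zeta_E(\lambda)>0$. Only $F$ and $\Theta$ are random, and $\Omega$ is always active.

Among the sites satisfying \eqref{window}, choose at least $t^{1/3}/(9s)^d$ at mutual distances greater than $4s$. They belong to $F$ independently, each with probability at least $cs^{-d}$. Those in $F$ also lie in $F_E$, because $\cC_E\subseteq Q_{2s}(o)$ by \eqref{localized}. Their expected number is at least $t^{1/4}$. By the Chernoff bound, the second condition for richness fails with probability at most $t^{-3}$. Averaging over $\Theta$, the first fails with probability at most $C|\Lambda|\varepsilon\leq t^{-3}$.

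Together with Proposition \ref{levels} and \eqref{boundary}, this shows that the terms of \eqref{target} not treated in Step 3 have total weight at most $Ct^{-3}$. Since $\|\varphi_r\|_{L^1}=\|\varphi\|_{L^1}$, the proposition follows.
\end{proof}

\begin{lemma}\label{infinite}
For large $t$, $\|\varphi_r*(\zeta\nu)\|_{L^1}\leq Ct^{-3}$.
\end{lemma}
\begin{proof}
Let $\Lambda'$ be a cube tiled by translates of $\Lambda$, and let $H_0$ be the direct sum of the operators of the tiles. The matrix $B=H_{\Lambda'}-H_0$ involves only boundary sites of the tiles. Its norm is at most $2d$, and its rank is at most $C|\Lambda'|/L$.

In each typical tile, select the interior eigenpairs with eigenvalue in $[0,\delta]$. Let $P$ be the orthogonal projection onto the span of all the selected eigenfunctions. By \eqref{localized}, these are bounded by $r^3$ on the boundaries of the tiles. Since $P$ is block diagonal, $\|BP\|\leq2d|\Lambda|r^3$. Put
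\[
H_1=H_0+(1-P)B(1-P).
\]
Then $\|H_{\Lambda'}-H_1\|\leq r^2$, so the ordered eigenvalues of these two operators differ by at most $r^2$.

The selected eigenpairs are common to $H_0$ and $H_1$. By \eqref{boundary}, the expected number of other eigenvalues of $H_0$ in $(-\infty,\delta]$ is at most $Ct^{-3}|\Lambda'|$. By the bound on the rank, the same holds for $H_1$.

The map $\lambda\mapsto\zeta(\lambda)\varphi_r(\cdot-\lambda)$, with values in $L^1$, is bounded and has Lipschitz constant $C/r$. Hence
\[
\|\varphi_r*(\zeta\nu_{\Lambda'})-\varphi_r*(\zeta\nu_\Lambda)\|_{L^1}\leq Ct^{-3}+Cr.
\]
Let $\Lambda'$ grow with $t$ fixed, and use Proposition \ref{smooth} and Fatou's lemma.
\end{proof}

\begin{theorem}\label{main}
Let $d\geq2$, and let $V_x$, $x\in\Z^d$, be bounded, nonconstant i.i.d.\ real random variables. The density of states of $-\Delta+V$ on $\ell^2(\Z^d)$ is absolutely continuous in a neighbourhood of the minimum, and in a neighbourhood of the maximum, of its support.
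\end{theorem}
\begin{proof}
Put $J=(-\infty,\delta/4)$. The measure $(1-\zeta)\nu$ is supported in $[\delta/3,\infty)$, so $\|\varphi_r*((1-\zeta)\nu)\|_{L^1(J)}\leq Cr$. By Lemma \ref{infinite}, for all large $t$,
\[
\|\Phi_{2^{-t}}*\nu-\Phi_{2^{-t+1}}*\nu\|_{L^1(J)}\leq Ct^{-3}.
\]
Thus $\Phi_{2^{-t}}*\nu$ converges in $L^1(J)$. It also converges to $\nu$ in the sense of distributions. So $\nu$ has a density on $J$.

Conjugation by $(-1)^{x_1+\dotsb+x_d}$ transforms $c_0-H$ into the operator with potential $b-V$. This gives the result at the other end.
\end{proof}

\section{The lamplighter on $\Z^d$ revisited.}

Let $\Gamma$ be a countable group, and let $\tau$ be a symmetric probability measure on $\Gamma$ which is not concentrated at the identity. Fix $0<\alpha<1$ and consider the following random walk on $\Gamma\wr\Z^d$. With probability $1-\alpha$, the lamplighter moves to a uniformly chosen neighbour. With probability $\alpha$, he multiplies the lamp at his position by an element of law $\tau$. Denote by $\mathcal{M}$ the Markov operator on $\ell^2(\Gamma\wr\Z^d)$.

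\begin{theorem}
If $d\geq2$, then $\mathcal{M}$ has purely absolutely continuous spectrum in a neighbourhood of each end of its spectrum. In particular, this holds for the simple random walk on $C_2\wr\Z^d$ with the standard generators.
\end{theorem}
\begin{proof}
We recall the correspondence of Grabowski and Vir\'ag. Let $\xi_x$, $x\in\Z^d$, be i.i.d., distributed according to the spectral measure of $\tau$. Thus $|\xi_x|\leq1$ and $\EE\xi_x^k=\tau^{*k}(1_\Gamma)$. Their variance is $\sum_{\gamma\neq1_\Gamma}\tau(\gamma)^2>0$.

Condition on the moves of the lamplighter, and suppose that he switches the lamp at $x$ exactly $k_x$ times. All the lamps return to the identity with probability $\prod_x\tau^{*k_x}(1_\Gamma)=\EE\prod_x\xi_x^{k_x}$. Summing over closed trajectories, the return probability at time $k$ equals $\EE\langle M_\xi^k\delta_0,\delta_0\rangle$, where
\[
(M_\xi f)(x)=\frac{1-\alpha}{2d}\sum_{y\sim x}f(y)+\alpha\xi_xf(x).
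\]
So the spectral measure of $\mathcal{M}$ at the identity is the density of states of $M_\xi$. Up to an affine transformation, $M_\xi$ is an operator covered by Theorem \ref{main}.

By invariance, all Dirac functions on the group have the same spectral measure. Hence its support is the spectrum of $\mathcal{M}$, and every set of measure zero for it has zero spectral projection. The theorem follows.
\end{proof}

\begin{remark}
{\rm Both theorems are false for $d=1$. For a Bernoulli potential at large disorder, that is for $\Gamma=C_2$ and $\alpha$ close to $1$ in \eqref{reduction}, the measure is purely singular \cite{MM,GS}. Our proof says nothing about the middle of the spectrum, and it does not show that the density is bounded. Nor does it cover the switch-walk-switch operator of \cite{ST}, which corresponds to $b=\infty$. In that case Lemma \ref{cone} fails, and the spectral measure has a dense set of atoms \cite{LNW}.}
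\end{remark}

\begin{thebibliography}{99}

\bibitem{AGKW} M. Aizenman, F. Germinet, A. Klein and S. Warzel, On Bernoulli decompositions for random variables, concentration bounds, and spectral localization, {\it Probab. Theory Related Fields} {\bf 143} (2009), 219--238.

\bibitem{Bor} C. Bordenave, Logarithmic regularity of spectral measures on infinite graphs, arXiv:2606.03006.

\bibitem{BSV} C. Bordenave, A. Sen and B. Vir\'ag, Mean quantum percolation, {\it J. Eur. Math. Soc.} {\bf 19} (2017), 3679--3707.

\bibitem{Bou} J. Bourgain, An application of group expansion to the Anderson--Bernoulli model, {\it Geom. Funct. Anal.} {\bf 24} (2014), 49--62.

\bibitem{BK} J. Bourgain and C. Kenig, On localization in the continuous Anderson--Bernoulli model in higher dimension, {\it Invent. Math.} {\bf 161} (2005), 389--426.

\bibitem{CKM} R. Carmona, A. Klein and F. Martinelli, Anderson localization for Bernoulli and other singular potentials, {\it Comm. Math. Phys.} {\bf 108} (1987), 41--66.

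\bibitem{Ch} V. Chulaevsky, Universality of smoothness of density of states in arbitrary higher-dimensional disorder under non-local interactions I, preprint, 2016.

\bibitem{CS} W. Craig and B. Simon, Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices, {\it Comm. Math. Phys.} {\bf 90} (1983), 207--218.

\bibitem{DS} J. Ding and C. Smart, Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice, {\it Invent. Math.} {\bf 219} (2020), 467--506.

\bibitem{DK} H. von Dreifus and A. Klein, A new proof of localization in the Anderson tight binding model, {\it Comm. Math. Phys.} {\bf 124} (1989), 285--299.

\bibitem{FS} J. Fr\"ohlich and T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, {\it Comm. Math. Phys.} {\bf 88} (1983), 151--184.

\bibitem{GS} R. Grigorchuk and B. Simanek, Spectra of Cayley graphs of the lamplighter group and random Schr\"odinger operators, arXiv:1902.10129.

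\bibitem{GZ} R. Grigorchuk and A. \.Zuk, The lamplighter group as a group generated by a 2-state automaton, and its spectrum, {\it Geom. Dedicata} {\bf 87} (2001), 209--244.

\bibitem{Im} J. Imbrie, Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder, {\it Rev. Math. Phys.} {\bf 33} (2021), 2150024.

\bibitem{Ke} H. Kesten, Aspects of first passage percolation, Lecture Notes in Math. {\bf 1180}, Springer, 1986, 125--264.

\bibitem{Ki} S. Kittle, Absolutely continuous self-similar measures with exponential separation, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 57} (2024).

\bibitem{KV} M. Kotowski and B. Vir\'ag, Dyson's spike for random Schroedinger operators and Novikov--Shubin invariants of groups, arXiv:1602.06626.

\bibitem{LNW} F. Lehner, M. Neuhauser and W. Woess, On the spectrum of lamplighter groups and percolation clusters, {\it Math. Ann.} {\bf 342} (2008), 69--89.

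\bibitem{LZ} L. Li and L. Zhang, Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle, {\it Duke Math. J.} {\bf 171} (2022), 327--415.

\bibitem{MM} F. Martinelli and L. Micheli, On the large-coupling-constant behavior of the Liapunov exponent in a binary alloy, {\it J. Stat. Phys.} {\bf 48} (1987), 1--18.

\bibitem{ST} F. Scarabotti and F. Tolli, Harmonic analysis of finite lamplighter random walks, {\it J. Dyn. Control Syst.} {\bf 14} (2008), 251--282.

\bibitem{Ti} \'A. Tim\'ar, Boundary-connectivity via graph theory, {\it Proc. Amer. Math. Soc.} {\bf 141} (2013), 475--480.

\bibitem{Va} P. Varj\'u, Absolute continuity of Bernoulli convolutions for algebraic parameters, {\it J. Amer. Math. Soc.} {\bf 32} (2019), 351--397.

\bibitem{We} F. Wegner, Bounds on the density of states in disordered systems, {\it Z. Phys. B} {\bf 44} (1981), 9--15.

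\end{thebibliography}

\end{document}
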